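\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=black]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
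\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\ie}{{\it i.e.}, }
\newcommand{\cf}{{\it cf. }}

\begin{document}
\title[De Rham--Betti classes with totally real coefficients]{Filtered de Rham--Betti classes with totally real coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the filtered de Rham--Betti realization with totally real coefficients is full, in every degree, on abelian varieties over $\Qb$ whose Hodge group has no compact real factor. This case of the period conjecture is deduced from an analytic subgroup theorem for Siegel varieties, which rests on a transcendence criterion for leaves of algebraic foliations.
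\end{abstract}

\maketitle

\section*{Introduction}
Let $A$ be an abelian variety over $\Qb\subset\C$. Grothendieck's period conjecture predicts that a class in $H^{2p}_{\dr}(A/\Qb)$ whose periods all lie in $(2\pi i)^p\,\Qb$ is a linear combination of Hodge classes. This is the de Rham--Betti conjecture with algebraic coefficients (see \cite[\S 7.5]{An2}, \cite{BC} and \cite{KSV}). It makes two assertions: that such a class has type $(p,p)$, and that it keeps this type when its Betti coefficients are replaced by their Galois conjugates.

For $p=1$ both assertions follow from W\"ustholz's analytic subgroup theorem (\cite{Wu}, \cite{HW}). In higher degree, the results of Kreutz, Shen and Vial \cite{KSV} and of Ji \cite{Ji} concern special families, such as products of elliptic curves and certain abelian varieties of small dimension. The analytic subgroup theorem controls linear relations among the periods of $H^1$, and these do not distinguish two reductive groups with the same commutant. An analogue of it for Shimura varieties has been conjectured by Gao, Ullmo and Yafaev \cite{GUY}, with a view to quadratic relations.\\

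Here we address the second assertion, in arbitrary degree and dimension, for totally real coefficients. Let $\omega\in\Fil^pH^{2p}_{\dr}(A/\Qb)$ be a class such that the ratios of its nonzero periods are totally real algebraic numbers. Theorem \ref{main} says that {\it $\omega$ is fixed by every noncompact simple factor of the real Hodge group of $A$}. When there is no compact factor, $\omega$ is therefore a linear combination of Hodge classes, and we obtain the fullness statement of Corollary \ref{full}. This applies to every abelian variety with Hodge group $\Sp_{2g}$, or $\Res_{E/\Q}\Sp_{2d}$ with $E$ totally real, and to all products of these. Already for powers of a fourfold with Hodge group $\Sp_8$, neither Hodge theory nor the knowledge of linear period relations gives the result (see Example \ref{ex}).\\

The proof takes place on a Siegel variety. If $F$ is the field of coefficients, the stabilizer of the class defines a complex submanifold $\cD$ through the moduli point of $A\otimes F$. The de Rham hypothesis makes the Taylor expansions of modular functions along $\cD$ algebraic. The Betti and Hodge hypotheses provide a rational subgroup whose real orbits in $\cD$ are swept out by holomorphic discs. Because of these discs, unexpectedly few linear conditions suffice to make a modular form very small on $\cD$ (Proposition \ref{thin}). On the other hand, modular forms interpolate jets of very high order along $\cD$, unless $\cD$ contains an algebraic curve through the given point (Proposition \ref{interp}). The two estimates are incompatible (Theorem \ref{criterion}). So the curve exists, and its monodromy gives the conclusion.\\

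We do not prove the de Rham--Betti conjecture in full. The Hodge type is a hypothesis, the coefficients have to be totally real, and the method says nothing about compact factors, in particular about abelian varieties with complex multiplication (see Remark \ref{limits}).

\subsubsection*{Notation}
We denote by $F$ a totally real number field with a fixed embedding $\iota\colon F\to\R$. For an $F$-vector space $W$ and an embedding $\sigma\colon F\to\R$ we set $W_\sigma=W\otimes_{F,\sigma}\R$, and we set $W_\C=W_\iota\otimes_\R\C$. The letters $c,C$ stand for positive constants which may change from line to line. They depend on the geometric data only, and never on the parameters $\lambda,D,M,N,T$.

\section{De Rham--Betti classes}

\subsection{The two algebraic structures}\label{two}
Let $A$ be an abelian variety over $\Qb$, let $V=H_1(A(\C),\Q)$, let $\psi$ be a polarization form on $V$ and let $I$ be the complex structure on $V_\R$. We choose the sign so that $\psi(u,Iu)$ is positive definite. By the comparison isomorphism, the dual $V_{\dr}$ of $H^1_{\dr}(A/\Qb)$ is a $\Qb$-structure on $V_\C$. We say that a subspace of a tensor construction on $V_\C$ is {\it de Rham algebraic} if it is defined over $\Qb$ for this structure.

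Let $\fg\subset\fsp(V)$ be the Lie algebra of the Hodge group $\Hg(A)$. It is reductive, $\fg_\R$ contains $I$, and the rational classes killed by $\fg$ are the Hodge classes. By Deligne's theorem \cite[Thm. 2.11 \& Prop. 2.9]{De} the line spanned by a Hodge tensor is de Rham algebraic. As $\fg$ is the annihilator of these tensors, $\fg_\C$ is de Rham algebraic.

The operator $\ad I$ has eigenvalues $0,\pm2i$ on $\fsp(V_\C)$. For a real subalgebra $\fa$ stable under $\ad I$ we write
\[\fa_\C=\fa^-\oplus\fa^0\oplus\fa^+\]
for the eigenspace decomposition, labelled so that $\fa^0\oplus\fa^+$ is the stabilizer of the Hodge filtration. The spaces $\fa^-$ and $\fa^+$ are complex conjugate, and the subalgebra they generate is an ideal of $\fa_\C$. Conjugation by $I=\exp(\frac{\pi}{2} I)$ is a Cartan involution of $\fsp(V_\R)$ and it preserves $\fa$. Hence $\fa$ is reductive and its centre consists of semisimple endomorphisms. If $\fa$ is simple, it is noncompact if and only if $\fa^-\neq0$.

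\begin{defn}\label{defclass}
A {\it filtered de Rham--Betti class} with coefficients in $F$ is an element $s\in H^{2p}(A(\C),F)$ such that some nonzero complex multiple of $s$ lies in $\Fil^pH^{2p}_{\dr}(A/\Qb)$. We say that $A$ has {\it no compact factor} if $\fg_\R$ is a direct sum of noncompact simple Lie algebras.
\end{defn}

We do not require the multiplier to be $(2\pi i)^p$.

\subsection{The annihilator of a class}
We use the following consequence of the analytic subgroup theorem (see \cite{Wu}, \cite{HW} and \cite{KSV}).

\begin{thm}[W\"ustholz]\label{wus}
An endomorphism of $V_\C$ which preserves both $V\otimes\Qb$ and $V_{\dr}$ belongs to $\End(A)\otimes\Qb$.
\end{thm}

\begin{lemma}\label{ann}
Let $s$ be a filtered de Rham--Betti class with coefficients in $F$ and let $\fj$ be its annihilator in $\fg_F=\fg\otimes F$. Then:
\begin{enumerate}
\item $\fj_\iota$ contains $I$, and $\fj$ is reductive;
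\item every semisimple ideal of $\fj_\C$ or of $\fg_\C$ is de Rham algebraic;
\item the centre $\fz$ of $\fj$ commutes with $\fg$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $s$ is real and lies in $\Fil^p$, so it has type $(p,p)$ and is killed by $I$. This gives (1). Since $\fg_\C$ and $\C s$ are de Rham algebraic, so is $\fj_\C$. The centre and the simple ideals of a reductive Lie algebra defined over $\Qb$ are defined over $\Qb$, whence (2).

The unital associative algebra generated by $\fz_\C$ is a product of copies of $\C$, and it is defined over $\Qb$ for both structures. Its primitive idempotents therefore preserve $V\otimes\Qb$ and $V_{\dr}$. By Theorem \ref{wus} they commute with $\fg$, and (3) follows.
\end{proof}

\section{Noetherian germs and interpolation}

\subsection{Noetherian germs}
Let $n\geq1$, let $\cO=\C\{z_1,\dots,z_n\}$ and let $\fm$ be its maximal ideal.

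\begin{defn}\label{noeth}
A {\it Noetherian germ over $\Qb$} is a tuple $f=(f_1,\dots,f_m)$ of elements of $\fm$, with $f_j=z_j$ for $j\leq n$, which extends to a tuple $(f_1,\dots,f_q)$ of elements of $\cO$ such that $f_i(0)\in\Qb$ and
\[\frac{\partial f_i}{\partial z_j}=P_{ij}(f_1,\dots,f_q),\qquad P_{ij}\in\Qb[X_1,\dots,X_q],\]
for all $i\leq q$ and $j\leq n$. We denote by $\cL\subset(\C^m,0)$ the image of $f$, a smooth germ of dimension $n$. We say that $f$ {\it contains a curve} if $\cL$ contains a branch at $0$ of an algebraic curve in $\C^m$.
\end{defn}

Fix such a germ. Let $R=\C[X_1,\dots,X_m]$ and let $R_D$ be the space of polynomials of degree at most $D$. We regard $\cO$ as an $R$-algebra through $f$, and we also write $R_D$ for its image in $\cO$. The multiplicity estimate of Gabrielov and Khovanskii \cite[Thm. 1]{GK} is polynomial in the degree, so it gives the following.

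\begin{thm}[Gabrielov--Khovanskii]\label{gk}
There is an integer $a\geq1$ such that, for $\delta\geq2$ and $Q_1,\dots,Q_n\in R_\delta$, the dimension of $\cO/(Q_1,\dots,Q_n)\cO$ over $\C$ is either infinite or at most $\delta^a$.
\end{thm}

\begin{lemma}\label{hs}
Let $J\subset(X_1,\dots,X_m)$ be an ideal of $R$ generated in degree at most $\delta$, with $\delta\geq2$. If $\cO/J\cO$ has Krull dimension at most $t$, then
\[\dim_\C\cO/(J\cO+\fm^k)\leq\delta^ak^t\qquad\text{for all }k\geq1.\]
\end{lemma}

\begin{proof}
Choose linear forms $\ell_1,\dots,\ell_t$ in $z_1,\dots,z_n$ such that the ideal $J'=(J,\ell_1,\dots,\ell_t)\cO$ is $\fm$-primary. Then $n$ general $\C$-linear combinations of its generators form a system of parameters, so $\dim_\C\cO/J'\leq\delta^a$ by Theorem \ref{gk}. By Nakayama's lemma $\cO/(J\cO+\fm^k)$ is spanned by the products of $\delta^a$ elements with the monomials of degree less than $k$ in the $\ell_i$. There are at most $k^t$ such monomials.
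\end{proof}

\subsection{Interpolation}

\begin{propose}\label{interp}
Suppose that $f$ contains no curve. There is an integer $\kappa\geq1$ such that the map $R_D\to\cO/\fm^{\lambda D}$ is surjective for all integers $\lambda\geq2$ and $D\geq\lambda^\kappa$.
\end{propose}

\begin{proof}
Put $\rho=2\lambda$, $e_0=2$ and $e_{i+1}=m!\,e_i^a\rho^m$. We construct polynomials $Q_1,\dots,Q_m$ such that, with $J_0=0$ and $J_i=(Q_1,\dots,Q_i)$,
\begin{equation}\label{chain}
Q_{i+1}\in R_{e_{i+1}},\qquad Q_{i+1}(f)\in J_i\cO+\fm^{\rho e_{i+1}},
\end{equation}
and such that the zero set $Z_i\subset\C^m$ of $J_i$ has dimension $m-i$ at the origin.

Suppose that $J_i$ is given and that $t=m-i\geq1$. We claim that the germ $Z_i\cap\cL$ has dimension at most $t-1$. Otherwise $\cL$ contains a $t$-dimensional branch of $Z_i$. Cutting by $t-1$ general hyperplanes through $0$, we then find a branch of an algebraic curve in $\cL$, which is excluded.

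Write $e=e_{i+1}$ and let $K$ be the kernel of $R_e\to\cO/(J_i\cO+\fm^{\rho e})$. By Lemma \ref{hs} its codimension in $R_e$ is at most $e_i^a(\rho e)^{t-1}<e^t/t!$. On the other hand, the polynomials vanishing on a given $t$-dimensional irreducible variety have codimension at least $\binom{e+t}{t}\geq e^t/t!$ in $R_e$. Hence a general element $Q_{i+1}$ of $K$ vanishes identically on no $t$-dimensional component of $Z_i$. It vanishes at the origin, and the construction is complete.

Let $b=e_m^a$. We prove by descending induction on $i$ that
\begin{equation}\label{surj}
\cO=R_{k+b}+J_i\cO+\fm^{\rho k}\qquad\text{for all }k\geq0.
\end{equation}
For $i=m$, Lemma \ref{hs} gives $\dim_\C\cO/J_m\cO\leq b$. Thus $\fm^b\subset J_m\cO$, and \eqref{surj} holds because $z_1,\dots,z_n\in R_1$.

Assume \eqref{surj} for $i+1$, write $e=e_{i+1}$, and argue by induction on $k$. Any $u\in\cO$ can be written
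\[u\equiv P+Q_{i+1}u'\pmod{J_i\cO+\fm^{\rho k}},\qquad P\in R_{k+b},\quad u'\in\cO.\]
If $k\leq e$, then $Q_{i+1}u'$ lies in $J_i\cO+\fm^{\rho k}$ by \eqref{chain}. If $k>e$, there is $P'\in R_{k-e+b}$ with $u'-P'\in J_i\cO+\fm^{\rho(k-e)}$. By \eqref{chain} we get $u\equiv P+Q_{i+1}P'$, and this polynomial lies in $R_{k+b}$. This proves \eqref{surj}.

Taking $i=0$ and $k=D-b$, we see that $R_D\to\cO/\fm^{\lambda D}$ is surjective whenever $D\geq2b$. By the definition of the $e_i$, we have $2b\leq\lambda^\kappa$ with $\kappa$ independent of $\lambda$.
\end{proof}

\subsection{Thin germs}
For $P\in R$ let $|P|_1$ be the sum of the absolute values of its coefficients. To make $P(f)$ as small as $e^{-N}$ near the origin, one expects to need about $N^n$ linear conditions on $P$. We single out the germs for which fewer suffice.

\begin{defn}\label{defthin}
The germ $f$ is {\it thin} if there are a polydisc $\Delta$ around $0$ and a constant $C$ with the following property. For all integers $N\geq D\geq3$ there is a subspace $W\subset R_D$ of codimension at most $CDN^{n-1}(\log N)^C$ such that
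\[\sup_\Delta|P(f)|\leq e^{-N}|P|_1\qquad\text{for all }P\in W.\]
\end{defn}

The proof of the next result uses an interpolation determinant, a device due to Laurent \cite{La}.

\begin{thm}\label{criterion}
A thin Noetherian germ over $\Qb$ contains a curve.
\end{thm}

\begin{proof}
Suppose that it does not. Let $\lambda$ be a large integer, $D=\lambda^\kappa$ and $M=\lambda D$. Let $S=\dim_\C\cO/\fm^M$, so that $M^n/n!\leq S\leq M^n$. By Proposition \ref{interp} there are $S$ monomials $X^\alpha\in R_D$ such that
\[\eta=\det\Big(\frac1{\beta!}\,\partial^\beta(f^\alpha)(0)\Big)_{\alpha,\ |\beta|<M}\neq0.\]

Let $K$ be a number field containing the $f_i(0)$ and the coefficients of the $P_{ij}$, and let $d$ be a common denominator of these numbers. The operator $\partial/\partial z_j$ is induced by the derivation $\sum_iP_{ij}\,\partial/\partial X_i$ of $K[X_1,\dots,X_q]$. Applied to a polynomial of degree $k$, this derivation raises the degree by at most $C$, and it multiplies $|\cdot|_1$ by at most $Ck$ in every complex embedding of $K$. It follows that, after multiplication by $M!\,d^{CM}$ with $C$ a suitable integer, the entries of our matrix are algebraic integers whose conjugates are at most $e^{CM\log M}$ in absolute value. Taking the norm from $K$ to $\Q$, we obtain
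\begin{equation}\label{lower}
\log|\eta|\geq-CSM\log M.
\end{equation}

Now apply Definition \ref{defthin} with $N=\lceil M(\log M)^2\rceil$. The codimension of $W$ is at most $CM^n(\log M)^C/\lambda$. Since $M=\lambda^{\kappa+1}$, this is less than $S/2$ for large $\lambda$. Give the span of the $S$ monomials the Hermitian product for which they are orthonormal. It has an orthonormal basis with at least $S/2$ members in $W$, and passing to this basis does not change $|\eta|$. Each member $P$ has $|P|_1\leq\sqrt S$. By Cauchy's inequalities the Taylor coefficients of $P(f)$ of order less than $M$ are at most $e^{CM}$, and at most $e^{CM-N}$ if $P\in W$. Therefore
\[\log|\eta|\leq CSM-\tfrac12SM(\log M)^2.\]
For large $\lambda$ this contradicts \eqref{lower}.
\end{proof}

\section{Fullness with totally real coefficients}

\subsection{Siegel varieties}\label{siegel}
Let $(U,\psi)$ be a symplectic space over $\Q$ and let $\Lambda\subset U$ be a self-dual lattice. Let $\cH$ be the Siegel space of $U_\R$, an open subset of the Lagrangian Grassmannian of $U_\C$. A point $z\in\cH$ gives a complex structure $I_z$ and a Euclidean norm $|u|_z^2=\psi(u,I_zu)$ on $U_\R$, and $|u|_{hz}=|h^{-1}u|_z$ for $h\in\Sp(U_\R)$. Put
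\[\mu(z)=\min\{|u|_z^2:u\in\Lambda,\ u\neq0\}.\]
This function is invariant under $\Sp(\Lambda)$. If $z,z'$ stay in a compact set, then $\mu(hz)/\mu(hz')$ is bounded independently of $h$.

Let $\Gamma(3)\subset\Sp(\Lambda)$ be the principal congruence subgroup. Then $\Gamma(3)\backslash\cH=\cA(\C)$, where $\cA$ is a smooth variety over $\Qb$ carrying a universal abelian scheme. Fix $y\in\cH$ whose image, again denoted by $y$, lies in $\cA(\Qb)$. The terminology of \S\ref{two} applies to $U$, viewed as the homology of the fibre at $y$, with $I=I_y$.

The Hodge line bundle is ample on the minimal compactification of $\cA$ (see \cite[Ch. V]{FC}). So there are cusp forms $\Theta_0,\dots,\Theta_m$ of the same weight, defined over $\Qb$, which embed $\cA$ in $\mathbb P^m$. We may assume that $\Theta_0(y)\neq0$ and that $\Theta_i(y)=0$ for $i\geq1$. Write $\|\cdot\|$ for the Petersson norm. After multiplying the $\Theta_i$ by a small rational number we have
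\begin{equation}\label{decay}
\|\Theta_i\|(z)\leq e^{-c/\mu(z)}\qquad\text{for all }z\in\cH.
\end{equation}
Indeed, it is enough to treat the finitely many translates of $\Theta_i$ under $\Sp(\Lambda)$ on Siegel's fundamental domain. There, if $Y$ is the imaginary part of the period matrix, the norm of a cusp form is at most $Ce^{-c\tr Y}$ (see \cite[\S 3 \& \S 5]{Kl}), while $\mu(z)\geq c/\tr Y$.

Let $\fl\subset\fsp(U_\R)$ be a semisimple subalgebra, stable under $\ad I$, with $\fl^-\neq0$. Let $L$ be the connected real algebraic group with Lie algebra $\fl$. The orbit
\[\cD=L(\R)^0\cdot y\]
is a complex submanifold of $\cH$, of dimension $n=\dim\fl^-$, and it is open in the orbit $L(\C)\cdot y$. It is the product of the Hermitian symmetric domains attached to the noncompact simple ideals of $\fl$. Let $f_i$ be the germ at $y$ of the restriction of $\Theta_i/\Theta_0$ to $\cD$. After renumbering, $f_1,\dots,f_n$ are local coordinates on $\cD$.

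The vector fields used in the next proof are those underlying the higher Ramanujan equations (\cf \cite{Fo}).

\begin{lemma}\label{isnoeth}
If $\fl_\C$ is de Rham algebraic, then $f=(f_1,\dots,f_m)$ is a Noetherian germ over $\Qb$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the first de Rham homology bundle on $\cA$, with its symplectic form, Hodge filtration and Gauss--Manin connection $\nabla$. Let $\cP\to\cA$ be the smooth $\Qb$-variety of pairs $(x,e)$, where $e\colon\mathcal E_y\to\mathcal E_x$ is a symplectic isomorphism respecting the Hodge filtrations. Put $o=(y,\mathrm{id})$.

For $x$ near $y$ let $\Pi_x\colon\mathcal E_x\to\mathcal E_y$ be parallel transport. The map $g(x,e)=\Pi_x\circ e$ from a neighbourhood of $o$ to $\Sp(U_\C)$ lifts the period map. It is a local isomorphism, because the period map is one and the fibres on both sides are torsors under the stabilizer of the Hodge filtration. The form $g^{-1}dg=e^{-1}\nabla e$ is algebraic and defined over $\Qb$. So the condition $g^{-1}dg\in\fl_\C$ defines an algebraic foliation over $\Qb$, regular at $o$. Its leaf through $o$ corresponds to the germ of $L(\C)$ at the identity, and it projects submersively onto the germ of $\cD$.

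Choose $\dim\fl-n$ functions over $\Qb$, regular at $o$, whose differentials at $o$ are independent on the fibre of this submersion. Intersecting the foliation with their level sets, we get an algebraic foliation of rank $n$ over $\Qb$ whose leaf through $o$ maps isomorphically onto the germ of $\cD$. On a small affine neighbourhood of $o$ it is spanned by the regular vector fields dual to $d(\Theta_j/\Theta_0)$, $1\leq j\leq n$. These restrict to $\partial/\partial z_j$ on the leaf. Complete the $\Theta_i/\Theta_0$ to a finite set of generators of the coordinate ring of this neighbourhood. Their restrictions to the leaf satisfy Definition \ref{noeth}.
\end{proof}

\subsection{Orbits of rational subgroups}
Let $H\subset\Sp(U)$ be a connected semisimple subgroup defined over $\Q$ and let $\Gamma=H(\R)^0\cap\Gamma(3)$.

\begin{lemma}\label{cover}
There is a compact set $\Omega\subset H(\R)^0$ such that, for every $T\geq3$, the set $\{h\in H(\R)^0:\mu(hy)\geq1/T\}$ is covered by at most $C(\log T)^C$ sets $\Gamma h_i\Omega$ with $h_i\in H(\R)^0$.
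\end{lemma}

\begin{proof}
Let $S$ be a maximal $\Q$-split torus of $H$. By reduction theory \cite[12.2 \& 13.1]{Bo} we have $H(\R)=\Gamma\,\Xi\,S(\R)^0\,\Omega_0$, with $\Xi\subset H(\Q)$ finite and $\Omega_0$ compact. Suppose that $h\in\Gamma\xi a\Omega_0$, with $\xi\in\Xi$ and $a\in S(\R)^0$, and that $\mu(hy)\geq1/T$. Then $|a^{-1}u|_y^2\geq c/T$ for all nonzero $u\in\xi^{-1}\Lambda$.

Each weight space of $S$ in $U$ is defined over $\Q$, so it contains such a vector $u$. Hence $\chi(a)\leq CT^{1/2}$ for every weight $\chi$. The weights are stable under inversion and generate the character group of $S$. Thus $\log a$ lies in a ball of radius $C\log T$, which is covered by $C(\log T)^{\dim S}$ balls of radius $1$.

This gives a covering by the required number of sets $\Gamma h_i'\Omega_1$, with $h_i'\in H(\R)$ and $\Omega_1$ a fixed compact set. Discard those $i$ for which $h_i'\Omega_1$ does not meet $H(\R)^0$, choose $h_i$ in this intersection for the others, and take $\Omega=\Omega_1^{-1}\Omega_1\cap H(\R)^0$.
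\end{proof}

The next argument is a variant of the maximum principle method of Siegel and of Andreotti--Grauert \cite{AG}. We apply it in one direction only.

\begin{propose}\label{thin}
Suppose that the Lie algebra of $H(\R)$ is contained in $\fl$ and contains a noncompact simple ideal $\fl_0$ of $\fl$. Then $f$ is thin.
\end{propose}

\begin{proof}
Let $E$ be a compact neighbourhood of $y$ in $\cD$ on which $\Theta_0$ does not vanish, and put $\cT=H(\R)^0\cdot E\subset\cD$. The domain attached to $\fl_0$ is a factor of $\cD$ of positive dimension, and its parallel copies lie in $H(\R)^0$-orbits. So we can choose finitely many holomorphic charts
\[\varphi_j\colon\{w\in\C^n:|w|\leq1\}\longrightarrow\cD,\]
where $|w|$ is the maximum norm, with two properties. First, the images of $\{|w|\leq1/2\}$ cover the compact set $\Omega E$. Second, writing $w=(w_1,w')$, each disc $w_1\mapsto\varphi_j(w_1,w')$ lies in an $H(\R)^0$-orbit. Trivialize the Hodge line bundle on each chart.

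Let $N\geq D\geq3$. For $P\in R_D$ with $|P|_1=1$, consider the cusp form $\Phi=\Theta_0^D\,P(\Theta_1/\Theta_0,\dots,\Theta_m/\Theta_0)$. By \eqref{decay} we have $\|\Phi\|(z)\leq e^{-c/\mu(z)}\leq1$ on $\cH$. We can therefore choose $T=CN$ so that
\begin{equation}\label{far}
\|\Phi\|\leq e^{-N}\ \text{ on }hE\qquad\text{whenever }\mu(hy)<1/T.
\end{equation}
Let the $h_i$ be given by Lemma \ref{cover} for this $T$. The Hodge line bundle and its norm are $\Sp(U_\R)$-equivariant. So the pull-back of $\Phi$ by $h_i\varphi_j$ is given by a holomorphic function $u_{ij}$, depending linearly on $P$, such that
\[e^{-C_1D}|u_{ij}(w)|\leq\|\Phi\|(h_i\varphi_j(w))\leq e^{C_1D}|u_{ij}(w)|\qquad\text{for }|w|\leq1,\]
with $C_1$ independent of $i$. Choose integers $C_2,C_3$, independent of $D$ and $N$, such that
\[e^{2C_1D}\,2^{1-C_2D}\leq\tfrac12,\qquad e^{2C_1D}\,2^{1-C_3N}\leq\tfrac12e^{-N}.\]
Expand $u_{ij}=\sum_{k\geq0}u_{ijk}(w')\,w_1^k$. Let $W\subset R_D$ be the subspace on which $u_{ijk}$ vanishes to order at least $C_3N$ at $w'=0$, for all $i,j$ and all $k<C_2D$. Its codimension is at most $CDN^{n-1}(\log N)^C$.

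Let $P\in W$ with $|P|_1=1$, and put $\theta=\sup_\cT\|\Phi\|\leq1$. Consider a point $z=h_i\varphi_j(w)$ of $\cT$ with $|w|\leq1/2$. The whole disc through $z$ in the direction $w_1$ lies in $\cT$, since $\cT$ is a union of orbits. Cauchy's inequalities on this disc give
\[|u_{ijk}(w')|\leq e^{C_1D}\theta\qquad\text{for all }k.\]
Moreover $u_{ijk}$ is bounded by $e^{C_1D}$ on the unit polydisc, so Schwarz's lemma gives
\[|u_{ijk}(w')|\leq e^{C_1D}\,2^{-C_3N}\qquad\text{for }k<C_2D.\]
Summing over $k$, we find $\|\Phi\|(z)\leq\frac12e^{-N}+\frac12\theta$.

By Lemma \ref{cover}, every point of $\cT$ either falls under \eqref{far} or is $\Gamma$-equivalent to such a point $z$. As $\|\Phi\|$ is $\Gamma$-invariant, we get
\[\theta\leq\max\big(e^{-N},\tfrac12e^{-N}+\tfrac12\theta\big),\]
\ie $\theta\leq e^{-N}$. Hence $|P(f)|\leq e^{CD-N}$ on $E$. Replacing $N$ by a constant multiple of it, we obtain the condition of Definition \ref{defthin}.
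\end{proof}

We arrive at an analytic subgroup theorem for $\cA$. The de Rham algebraic subalgebra $\fl_\C$ takes the place of the algebraic subspace in W\"ustholz's theorem, and the lattice $\Gamma$ that of the periods contained in it.

\begin{thm}\label{ast}
Let $y\in\cH$ lie over a point of $\cA(\Qb)$. Let $\fl\subset\fsp(U_\R)$ be a semisimple subalgebra, stable under $\ad I_y$, such that $\fl_\C$ is de Rham algebraic. Suppose that there are a semisimple $\Q$-subalgebra $\fh\subset\fsp(U)$ and a noncompact simple ideal $\fl_0$ of $\fl$ such that $\fl_0\subset\fh\otimes_\Q\R\subset\fl$. Then the germ of $\cD$ at $y$ contains a branch of an algebraic curve in $\cA_\C$.
\end{thm}

\begin{proof}
Being semisimple, $\fh$ is the Lie algebra of a connected $\Q$-subgroup $H$ of $\Sp(U)$. The germ $f$ is Noetherian over $\Qb$ by Lemma \ref{isnoeth} and thin by Proposition \ref{thin}. By Theorem \ref{criterion} it contains a curve. Since the $\Theta_i$ embed $\cA$ as a locally closed subvariety of $\mathbb P^m$, this curve defines a curve in $\cA_\C$.
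\end{proof}

\subsection{The main Theorem}
We return to the notation of Section 1.

\begin{propose}\label{normal}
Let $s$ be a filtered de Rham--Betti class with coefficients in $F$, with annihilator $\fj\subset\fg_F$. Let $\fh$ be an $F$-simple ideal of $\fj$ such that $\fh_\iota^-\neq0$. Then $\fh$ is an ideal of $\fg_F$.
\end{propose}

\begin{proof}
Let $U=V\otimes F$, regarded as a $\Q$-vector space, with the symplectic form $\mathrm{Tr}_{F/\Q}\circ\psi$. Since $F$ is totally real, $U_\R$ is the orthogonal sum of copies of $V_\R$ indexed by the embeddings $\sigma$ of $F$. Letting $I$ act on each copy defines a point $y\in\cH$. For any self-dual lattice $\Lambda$, the corresponding abelian variety is isogenous to $A^{[F:\Q]}$. So $y$ lies over $\cA(\Qb)$, and the de Rham structure on $U_\C$ is $\bigoplus_\sigma V_{\dr}$. We regard $\fg_F$ as a $\Q$-subalgebra of $\fsp(U)$, so that $\fg_F\otimes_\Q\R=\bigoplus_\sigma\fg_\R$.

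Let $\fb$ be the ideal of $\fg_F$ generated by $\fh$. It is semisimple. Put
\[\fl=\fh_\iota\oplus\bigoplus_{\sigma\neq\iota}\fb_\sigma.\]
This algebra is stable under $\ad I$, because $I$ belongs to $\fj_\iota$ and to $\fg_\R$. Its complexification is de Rham algebraic by Lemma \ref{ann}(2). It contains $\fh\otimes_\Q\R=\bigoplus_\sigma\fh_\sigma$, which in turn contains the noncompact ideal $\fh_\iota$ of $\fl$. By Theorem \ref{ast} there is a nonconstant morphism from a smooth connected complex algebraic curve $X$ to $\cA_\C$ which sends the germ of $X$ at some point into the germ of $\cD$ at $y$.

Let $N\subset\Sp(U)$ be the identity component of the Zariski closure of the monodromy group of $X$, and let $\fn$ be its Lie algebra. By the theorem of Deligne and Andr\'e \cite[Thm. 1]{An1}, $N$ is a normal subgroup of the generic Hodge group of $X$. The latter contains the Hodge group at $y$, which is $\Hg(A)$ acting diagonally. It is contained in $\Res_{F/\Q}\Hg(A)_F$, because the Hodge group at every point of $\cD$ is. Thus
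\[\fn\subset\fg_F\qquad\text{and}\qquad[\fg,\fn]\subset\fn.\]
In particular $\fn_\R$ is stable under $\ad I$, and the $F$-span $\fa$ of $\fn$ is an ideal of $\fg_F$.

We claim that
\begin{equation}\label{tangent}
0\neq\fn_\R^-\subset\fl^-.
\end{equation}
If $\fn_\R^-=0$, then $N(\R)^0$ fixes $y$ and is compact, so the monodromy group is finite. The period map is then a bounded holomorphic map on a finite cover of $X$, hence constant, which is absurd. For the inclusion we use a standard monodromy argument (\cf \cite{UY}). Let $Z$ be the Zariski closure, in the Lagrangian Grassmannian, of the image of the universal cover of $X$. It is stable under the monodromy group, so it contains $N(\C)\cdot y$. By analytic continuation it lies in the Zariski closure of $L(\C)\cdot y$. An orbit is open in its closure, and comparing tangent spaces at $y$ gives \eqref{tangent}.

The projection of $\fn_\R$ to the summand indexed by $\sigma$ is $\fa_\sigma$, and it commutes with $\ad I$. So \eqref{tangent} shows that $\fa_\iota^-\subset\fh_\iota^-$, that $\fa_\sigma^-\subset\fb_\sigma^-$ for all $\sigma$, and that $\fa_\sigma^-\neq0$ for some $\sigma$. Hence $\fa\cap\fb\neq0$. Let $\fc$ be an $F$-simple ideal of $\fg_F$ contained in $\fa\cap\fb$.

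The projection $\fg_F\to\fc$ is nonzero on $\fh$, since $\fh$ generates $\fb$. As $\fh$ is $F$-simple, it is injective on $\fh$, and therefore $\fc_\iota^-\neq0$. Now $\fc_\iota^-\subset\fa_\iota^-\subset\fh_\C$, and by complex conjugation $\fc_\iota^+\subset\fh_\C$. These two spaces generate a nonzero ideal of $\fg_\C$ contained in $\fh_\C$. The largest ideal of $\fg_\C$ contained in $\fh_\C$ is defined over $F$. Since it is nonzero and $\fh$ is $F$-simple, it is $\fh_\C$.
\end{proof}

\begin{thm}\label{main}
Let $A$ be an abelian variety over $\Qb$ and let $s$ be a filtered de Rham--Betti class on $A$ with coefficients in a totally real field $F$. Then $s$ is killed by every noncompact simple ideal of $\fg_\R$. If $A$ has no compact factor, then $s$ is an $F$-linear combination of Hodge classes.
\end{thm}

\begin{proof}
Write $\fj=\fz\oplus\fj'\oplus\fj''$, where $\fj'$ is the sum of the $F$-simple ideals $\fh$ with $\fh_\iota^-\neq0$ and $\fj''$ is the sum of the others. The element $I\in\fj_\iota$ commutes with the semisimple algebra $\fj''_\iota$, so it has no component there. Thus $I=I_0+I'$ with $I_0\in\fz_\iota$ and $I'\in\fj'_\iota$. By Lemma \ref{ann}(3) and Proposition \ref{normal},
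\[[I,\fg_\R]=[I',\fg_\R]\subset\fj'_\iota.\]
A noncompact simple ideal of $\fg_\R$ does not commute with $I$. It therefore meets the ideal $\fj'_\iota$ nontrivially, and is contained in it. This proves the first assertion. If $A$ has no compact factor, then $s$ is killed by $\fg$, and so are its components with respect to a basis of $F$ over $\Q$.
\end{proof}

\begin{cor}\label{full}
Let $A$ and $A'$ be abelian varieties over $\Qb$ with no compact factor. Let $u\colon H^i(A(\C),F)\to H^i(A'(\C),F)$ be an $F$-linear map whose complexification sends $\Fil^kH^i_{\dr}(A/\Qb)$ into $\Fil^kH^i_{\dr}(A'/\Qb)$ for all $k$. Then $u$ is an $F$-linear combination of morphisms of rational Hodge structures.
\end{cor}

\begin{proof}
By Poincar\'e duality and the K\"unneth formula, $u$ is a filtered de Rham--Betti class on $A\times A'$. The group $\Hg(A\times A')$ is contained in $\Hg(A)\times\Hg(A')$ and surjects onto both factors. So its real Lie algebra has trivial centre, and each simple ideal of it is isomorphic to a simple ideal for $A$ or for $A'$. Thus $A\times A'$ has no compact factor, and Theorem \ref{main} applies.
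\end{proof}

\begin{example}\label{ex}
Let $\fj_0\subset\fsp_8$ be the $\Q$-subalgebra constructed by Mumford \cite{Mu}. It acts absolutely irreducibly and its real form is $\mathfrak{sl}_2(\R)\oplus\mathfrak{su}_2\oplus\mathfrak{su}_2$. The first summand is defined over a totally real cubic field, and it gives a disc in the Siegel space. Let $F$ be a totally real extension of this cubic field with $[F:\Q]\geq36$, and let $x\in\fj_0\otimes F$ be a nonzero element of the first summand. For $g$ in a dense Zariski open subset of $\Res_{F/\Q}\Sp_8$, the conjugates of $gxg^{-1}$ span $\fsp_8$, because the adjoint representation is irreducible. Choose such a $g\in\Sp_8(F)$ and put $\fj=g(\fj_0\otimes F)g^{-1}$.

A very general point of the translated disc is a complex abelian fourfold $A$ with $\Hg(A)=\Sp_8$. A generator $s$ of $\bigwedge^9\fj$ is a class of type $(9,9)$ on $A^{18}$ with coefficients in $F$. It is not a combination of Hodge classes, since $\fj$ is not an ideal of $\fsp_8$. So Theorem \ref{main} fails without its arithmetic hypotheses. Moreover only the scalars commute with $\fj$, so Theorem \ref{wus} does not prevent such a pair $(A,s)$ from being defined over $\Qb$ in de Rham cohomology. Theorem \ref{main} does.
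\end{example}

\begin{remark}\label{limits}
Each restriction is used at a definite place. The field $F$ must be totally real for $\mathrm{Tr}_{F/\Q}\circ\psi$ to be a polarization. The Hodge type of $s$ makes the orbits of $\fh_\iota$ complex, and so provides the discs in Proposition \ref{thin}. Finally, the compact factors of the Hodge group, including its centre, fix the point $y$ and provide no discs. Proving that they fix $s$ would require a different argument.
\end{remark}

\end{document}
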